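\documentclass[reqno]{amsart}
\usepackage{amssymb}

\let\kappa=\varkappa
\let\eps=\varepsilon
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\GG{\mathcal G}
\def\MM{\mathcal M}
\def\cA{\mathcal A}
\def\wh{\widehat}
\def\wt{\widetilde}
\def\conj{\overline}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{splitthm}{Theorem}[mainthm]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Uniformization of weakly pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The uniformization theorem of Nemirovski and Shafikov is extended to weakly
pseudoconvex domains with real analytic boundaries in Stein manifolds. A local
equivalence of the boundaries gives a biholomorphism of the universal coverings
whenever the Segre maps of both boundaries have degree one, and a branched
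covering if this holds for the target only. The underlying continuation theorem
needs no pseudoconvexity. It also shows that proper holomorphic maps between
bounded domains with real analytic boundaries in $\C^n$ extend across the
boundary.
\end{abstract}

\maketitle

\section{Introduction}

A small piece of a real analytic boundary carries much information about the
domain behind it. Pinchuk~\cite{Pi1,Pi2} and Vitushkin, Ezhov and Kruzhilin
(see~\cite{Vi}) proved that a local equivalence between compact strictly
pseudoconvex real analytic hypersurfaces continues along every path, if the
target is either the sphere or non-spherical. Nemirovski and
Shafikov~\cite{NS} combined this with Kerner's theorem~\cite{Ke}. They showed
that Stein strictly pseudoconvex domains with locally equivalent real analytic
boundaries have the same universal covering, which includes the
characterization of the ball by Chern and Ji~\cite{CJ}. Huang and
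Xiao~\cite{HX} later treated spherical boundaries of Stein spaces with isolated
singularities.

Without strict pseudoconvexity, continuation theorems have required an
algebraic target. The closest result is due to Shafikov~\cite{Sh}: if
$\partial D$ is real analytic and simply connected and $\partial D'$ is real
algebraic, then a local equivalence extends to a proper holomorphic
correspondence. The case of a real analytic target is raised there as an open
problem.

In this paper both boundaries are real analytic and their Levi forms may
degenerate. One obstruction is visible at once. The map $(z,w)\mapsto(z^2,w)$
makes the boundary of the convex domain $\{|z|^4+|w|^2<1\}$ locally equivalent
to the sphere at most points, yet this domain is not biholomorphic to the ball.
Here the points $(\pm z,w)$ have the same Segre variety. Let us call a
hypersurface {\it primitive\/} if its Segre map has degree one at every point,
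that is, if near every point a generic point of the ambient manifold is
determined by its Segre variety (see \S\ref{quot}). Levi non-degenerate and
finitely non-degenerate hypersurfaces are primitive, and so is the boundary of
$\{|z|^4+|z|^6+|w|^2<1\}$.

A holomorphic map will be called a {\it branched covering\/} if every point of
the base has a neighbourhood onto which each component of its pre-image is
mapped properly and with finite fibres. All boundaries are assumed to be smooth.

\begin{mainthm}\label{mainA}
Let $D$ and $D'$ be relatively compact pseudoconvex domains with real analytic
boundaries in Stein manifolds of dimension $n\ge2$. If $\partial D'$ is
primitive, then every local equivalence from $\partial D$ to $\partial D'$
extends to a branched covering $\wt D\to\wt D'$ between the universal
coverings. If $\partial D$ is primitive too, this map is biholomorphic.
\end{mainthm}

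The main theorem of~\cite{NS} is the strictly pseudoconvex case. The example
above shows that neither primitivity assumption can be omitted. As
in~\cite{NS}, there are two special cases worth recording. We say that a
hypersurface is {\it nowhere algebraic\/} if no open piece of it is equivalent
to a piece of a real algebraic hypersurface.

\begin{splitthm}\label{A1}
If $\partial D$ is nowhere algebraic, then the map in Theorem~\ref{mainA} is
holomorphic across the boundary of~$\wt D$. If, in addition, both boundaries
are primitive, it identifies the universal coverings of the closed domains.
\end{splitthm}

\begin{splitthm}\label{A2}
Let $D$ be a relatively compact pseudoconvex domain with real analytic boundary
in a Stein manifold of dimension $n\ge2$. If $\partial D$ is spherical near one
point, then $\wt D$ is a branched covering of the ball.
\end{splitthm}

The main step is a continuation theorem of Pinchuk--Vitushkin type with no
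condition on the Levi form. Finite type is understood in the sense of D'Angelo:
the hypersurface contains no complex curves.

\begin{mainthm}\label{mainB}
Let $M$ and $M'$ be compact connected real analytic hypersurfaces of finite type
in complex manifolds of dimension $n\ge2$, and let $M$ be nowhere algebraic.
Then every local equivalence from $M$ to $M'$ continues along every path in $M$
as a finite holomorphic correspondence sending $M$ to~$M'$. If $M'$ is
primitive, it continues as a holomorphic map.
\end{mainthm}

Some restriction on $M$ is needed because of the spherical examples of Burns
and Shnider~\cite{BS}. (For strictly pseudoconvex hypersurfaces, the classical
theorems show that only the spherical ones have to be excluded.)

The same method settles the boundary regularity conjecture for real analytic
domains (see~\cite{DP2} and~\cite[\S8]{PSS}).

\begin{mainthm}\label{mainC}
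Every proper holomorphic map between bounded domains with real analytic
boundaries in $\C^n$, $n\ge2$, extends holomorphically to a neighbourhood of
the closure of its domain.
\end{mainthm}

This was proved for pseudoconvex domains by Baouendi--Rothschild~\cite{BR} and
Diederich--Forn\ae ss~\cite{DF2}. Diederich and Pinchuk proved it for
$n=2$~\cite{DP1} and for maps continuous up to the boundary~\cite{DP3}. Our
proof uses the pseudoconvex and the continuous cases.

Several of our tools are borrowed. Reflection in Segre varieties goes back to
Webster~\cite{We}, and the space of Segre varieties is used in~\cite{DF2,DP1}.
Continuation along Segre varieties and limits of the resulting analytic sets
are central to~\cite{DP1,DP3}; see also~\cite{Sh}. Iterated Segre varieties are
due to Baouendi, Ebenfelt and Rothschild~\cite{BER}, and the use of Kerner's
theorem comes from~\cite{NS}. There are two new observations. Two reflections
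always carry a local equivalence a definite distance along the {\it real\/}
hypersurface (Lemma~\ref{reach}). At all but finitely many of the points so
reached, finite type forces equicontinuity (Proposition~\ref{equi}). Hence a
sequence of local equivalences is either compact or gives rise to maps
collapsing an open set to a point. In the second case the collapsing maps
replace the developing map of a spherical hypersurface.

If neither boundary is primitive, one expects $D$ and $D'$ to have a common
branched covering. We prove this when a collapse exists
(Proposition~\ref{cover}) and when the boundaries have no infinitesimal
automorphisms (Proposition~\ref{rigid}). The latter result needs no
pseudoconvexity and answers the question from~\cite{Sh} for such boundaries. In
the remaining case we obtain the continuation along the boundary, but we have
not proved that it extends to the interior.

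\subsection*{Organization of the paper}
Section~2 sets up the reflection of germs between Segre quotients. Section~3
establishes the alternative between compactness and collapse and proves
Theorem~\ref{mainB}. Theorems~\ref{mainA} and~\ref{mainC} are proved in
Section~4.

\section{Generalities on Segre varieties}

From now on $n\ge2$, and a {\it hypersurface\/} is real analytic and of finite
type. Its Levi form is then non-degenerate on a dense open set. A compact real
analytic hypersurface in a Stein manifold is always of finite type~\cite{DF1}.

To avoid repeated passage to subsequences, we fix a free ultrafilter on the
natural numbers. The words `almost all~$\nu$' and all limits in $\nu$, of
points, maps or closed sets, refer to it.

`Subanalytic' means globally subanalytic. We use analytic cell decomposition and
definable choice~\cite{DM}. We also use that uniformly bounded sets of dimension
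$\le m$ in a subanalytic family have uniformly bounded $m$-dimensional volume;
this follows from uniform finiteness and the Cauchy--Crofton formula. For
Bishop's theorems on limits and extension of analytic sets of bounded volume,
see~\cite{Ch}.

\subsection{The Segre quotient}\label{quot}
Choose coordinates $(z,w)\in\C^{n-1}\times\C$ centred at $p\in M$ in which $M$
is given by $w=\theta(z,\bar z,\bar w)$. The Segre variety of a point $y$ in a
small neighbourhood $U\ni p$ is $Q_y=\{w=\theta(z,\bar y)\}$. We write
$x\perp y$ for $x\in Q_y$. This relation is symmetric, and $x\perp x$ if and
only if $x\in M$.

\begin{lem}\label{orth}
If $x\perp y$ for all $x,y\in S\subset U$, then $S$ is locally finite in~$U$.
\end{lem}

\begin{proof}
Put $S^\perp=U\cap\bigcap_{y\in S}Q_y$. From $S\subset S^\perp$ we get
$S\subset S^{\perp\perp}\subset S^\perp$. So each point $x$ of the analytic set
$S^{\perp\perp}$ satisfies $x\perp x$. This set lies in $M$ and is therefore
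discrete.
\end{proof}

By the Noether property, finitely many Taylor coefficients of
$\conj{\theta(\,\cdot\,,\bar y)}$ determine~$Q_y$. They form the holomorphic
{\it Segre map\/}~$\lambda$. Lemma~\ref{orth} applies to its fibre through~$p$,
so $\lambda$ is finite. For a suitable~$U$, let $\wh U$ be the normalization of
the analytic set $\lambda(U)$ and
$$
\kappa:U\to\wh U
$$
the induced finite open surjection. We call it the {\it Segre quotient\/}
centred at~$p$. Its germ at any $q\in M\cap U$ is a finite map onto a normal
germ whose generic fibres are those of the Segre map. Hence this germ depends
only on $(M,q)$. The hypersurface $M$ is primitive if all these germs are
biholomorphic.

We realize $\wh U$ as a closed analytic subset of the ball of radius~$2$ in
some~$\C^N$, with $\kappa^{-1}(0)=\{p\}$. After shrinking, all our data extend
to neighbourhoods of the closures and so are subanalytic.

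The relation $x\perp y$ depends only on $\kappa x$ and $\kappa y$. We use the
notation $\perp$ and $Q_y$ on $\wh U$ too, and put $\wh M=\kappa(M\cap U)$.
Then $\kappa^{-1}(\wh M)=M\cap U$, and Lemma~\ref{orth} holds on~$\wh U$. Two
more properties will be used.
\begin{itemize}
\item[(Q1)] The set $\MM=\{(x,y)\in\wh U\times\wh U: x\perp y\}$ is the zero set
of a function $\rho(x,y)$, holomorphic in $x$ and antiholomorphic in~$y$. It is
locally irreducible, and its two projections are open.
\item[(Q2)] Segre varieties with a common open piece coincide. Each of them
comes from finitely many points, and outside a proper analytic subset of $\wh U$
a point is determined by its Segre variety.
\end{itemize}
Indeed, $\rho$ is the product of the values of a defining function over the
fibres of $\kappa\times\kappa$. The full pre-image of $\MM$ is a manifold and
$\kappa$ is open, so every germ of $\MM$ is the image of a germ of this
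manifold. The rest is clear from the construction.

\subsection{Reflection of germs}
Let $\wh U$ and $\wh U'$ be Segre quotients of $M$ and~$M'$. Denote by $\GG$ the
space of germs of biholomorphisms $f:(\wh U,x)\to(\wh U',x')$ with the sheaf
topology. It is Hausdorff, and the maps $\pi f=x$ and $\pi'f=x'$ to the
{\it base points\/} are local homeomorphisms. Put $\|f\|=\max(|x|,|x'|)$.

We write $f\perp g$ if $\pi f\perp\pi g$ and $f\times g$ maps the germ of $\MM$
at $(\pi f,\pi g)$ into~$\MM'$. By (Q1) it then maps it onto a germ of $\MM'$,
so $f^{-1}\perp g^{-1}$. Thus everything below is symmetric in $M$ and~$M'$.

A germ is {\it real\/} if $f\perp f$. Equivalently, $\pi f\in\wh M$ and $f$ maps
$\wh M$ to~$\wh M'$. A local equivalence of $M$ and $M'$ induces a real germ.
Conversely, a real germ defines the finite correspondence
$\{f(\kappa x)=\kappa'x'\}$, which is a holomorphic map if $M'$ is primitive.
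Continuation as a correspondence in Theorem~\ref{mainB} means continuation by
real germs.

\begin{lem}\label{uniq}
{\rm(i)} The pairs with $f\perp g$ form an open and closed subset of the set of
pairs with $\pi f\perp\pi g$.

{\rm(ii)} If $g\perp f$, $g_1\perp f$ and $\pi g=\pi g_1$, then $g=g_1$.
\end{lem}

\begin{proof}
Part (i) follows from the local irreducibility of~$\MM$. In (ii), for $y$ near
$\pi g$, the map $f$ takes an open piece of $Q_y$ into both $Q'_{g(y)}$ and
$Q'_{g_1(y)}$. By (Q2), $g(y)=g_1(y)$ for generic~$y$.
\end{proof}

Call a sequence $f_\nu\in\GG$ {\it tame\/} if its base points converge to some
$(x,x')\in\wh U\times\wh U'$ and, for almost all~$\nu$, the germs $f_\nu$ and
$f_\nu^{-1}$ extend to holomorphic maps of fixed neighbourhoods of $x$ and~$x'$
into $\wh U'$ and~$\wh U$. By Montel's theorem, the extensions converge to
mutually inverse germs.

\begin{lem}\label{refl}
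Let $f_\nu$ be tame, let $g_\nu\perp f_\nu$, and let the base points of $g_\nu$
converge in $\wh U\times\wh U'$. Then $g_\nu$ is tame. If $f_\nu$ converges
in~$\GG$, then so does~$g_\nu$.
\end{lem}

\begin{proof}
Let $F_\nu\to F$ be the extensions of $f_\nu$ to a neighbourhood $V$ of
$x=\lim\pi f_\nu$, and let $(y,y')$ be the limit of the base points of~$g_\nu$.
Let $z$ range over a small polydisc about the $z$-coordinate of a pre-image
of~$x$. For $\eta$ near~$y$, the points $\kappa(z,\theta(z,\bar\eta))$ form a
piece $q_\eta\Subset V$ of~$Q_\eta$. Consider the analytic sets
$$
A_\nu=\{(\eta,\eta')\in W\times W': F_\nu(q_\eta)\subset Q'_{\eta'}\},
$$
where $W\ni y$ and $W'\ni y'$ are connected neighbourhoods. The set $A_\nu$
contains the germ of the graph of~$g_\nu$.

Since $F(q_y)$ has dimension $n-1$, it lies in $Q'_{\eta'}$ for only finitely
many~$\eta'$. So we can choose $W'$, and then~$W$, in such a way that $A_\nu$
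has no limit points on $W\times\partial W'$ for almost all~$\nu$. Then
$A_\nu\to W$ is finite. The component containing the graph of $g_\nu$ has
dimension $n$ and generic rank $n$ over~$W'$. By (Q2) it has one sheet over~$W$.
As $W$ is normal, it is the graph of a holomorphic map $W\to W'$. The same
argument applies to the inverse germs.

If $f_\nu$ converges in $\GG$, then almost all $A_\nu$ are equal, and (Q2) allows
only one component of this kind. So almost all $g_\nu$ are germs of one map, and
likewise their inverses.
\end{proof}

Lemmas~\ref{uniq} and~\ref{refl} give the following {\it lifting property}. Let
$f(t)$ be a path in $\GG$ and $y(t)\perp\pi f(t)$ a path in~$\wh U$. Then a germ
$g(0)\perp f(0)$ over $y(0)$ continues along $y(t)$, with $g(t)\perp f(t)$, for
as long as $\pi'g(t)$ stays in a compact subset of~$\wh U'$.

\subsection{Chains}
For $a\in\GG$ put
$$
T^k(a)=\{(g_1,\dots,g_k)\in\GG^k: a\perp g_1,\ g_1\perp g_2,\ \dots,\
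g_{k-1}\perp g_k\}.
$$
For a chain $\tau=(g_1,\dots,g_k)$, let $\ell(\tau)=g_k$, $e(\tau)=\pi g_k$ and
$\|\tau\|=\max\|g_i\|$. By the last two lemmas, the base points embed $T^k(a)$
properly in $(\wh U\times\wh U')^k$. We conjugate the complex structure of every
second factor, keeping that of the last one. Then $T^k(a)$ is a closed analytic
set of pure dimension $k(n-1)$. Its projection to the space of chains of points
of $\wh U$ starting from $\pi a$ is injective and locally biholomorphic.

A real germ is {\it regular\/} if both its base points are images of Levi
non-degenerate points. Regular germs are open and dense among the real ones.

\begin{lem}\label{family}
For fixed $k$, the sets $T^k(a)$ with $a$ regular are members of a single
subanalytic family. In particular, their volumes are uniformly bounded.
\end{lem}

\begin{proof}
Call a pair $x\perp y$ in $U$ non-degenerate if the map
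$\sigma(x,\bar y)=(x,T_xQ_y)$, defined on $\{x\perp y\}$, is locally
biholomorphic there. This means that the complexified Levi determinant does not
vanish, so the condition is symmetric. It implies that $\kappa$ is biholomorphic
near $x$ and~$y$. If $(x,y)$ is non-degenerate, so is $(y,y_1)$ for generic
$y_1\in Q_y$. By induction, for regular $a$ there is a dense set of chains in
$T^k(a)$ all of whose consecutive pairs of base points, in $\wh U$ and in
$\wh U'$, are images of non-degenerate pairs.

At such a pair, $f\perp g$ means $\sigma'\circ(f\times\bar g)=f_*\circ\sigma$,
where $f_*$ is the action of $f$ on tangent hyperplanes. So $\pi g$ and the
$1$-jet of $f$ leave finitely many possibilities for $\pi'g$. Once $\pi'g$ is
chosen, the $l$-jet of $g$ is a subanalytic function of the base points and the
$(l+1)$-jet of~$f$. Run this recursion starting from an arbitrary $k$-jet~$j$.
The resulting tuples of base points form a subanalytic family of sets $E_j$ of
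real dimension at most $m=2k(n-1)$. If $j$ is the jet of~$a$, then
$T^k(a)\subset\conj{E_j}$.

Decompose the family $\conj{E_j}\cap(\wh U\times\wh U')^k$ into analytic cells.
An $m$-dimensional cell of a fibre either lies in $T^k(a)$ or meets it in a set
of smaller dimension. Hence $T^k(a)$ is the closure of a union of cells, and
there are finitely many ways to form such a union.
\end{proof}

Let $a_\nu$ be regular germs. By Bishop's theorem, $T^k=\lim T^k(a_\nu)$ is an
analytic set of pure dimension $k(n-1)$. A point $x\in\wh M$ with $|x|\le1$ is
{\it exceptional\/} for the sequence if, for some $k\le4$, there is an
irreducible component $Y$ of $T^k$ which meets $\{\|\tau\|\le1\}$ and satisfies
$$
x\in e(Y)\subset Q_x.
$$
Finitely many components are involved, and Lemma~\ref{orth} applies to the
points coming from each of them. So {\it there are finitely many exceptional
points}. Exceptional points of $\wh M'$ are defined using~$a_\nu^{-1}$.

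\section{Analytic continuation along hypersurfaces of finite type}

\subsection{Real germs at a definite distance}

\begin{lem}\label{reach}
There is an $r_0\in(0,\frac12)$ with the following property. If $a$ is real and
$\|a\|<r<r_0$, then there is a chain $(b,c)\in T^2(a)$ such that
$\|b\|\le\frac12$, $\|c\|=r$, and $c$ lies in the connected component $N$ of $a$
in the set of real germs.
\end{lem}

\begin{proof}
Choose $R\le\frac12$ so small that $(z(y),\theta(z(y),\bar y_1))\in U$ whenever
$|\kappa y|,|\kappa y_1|\le R$. Since $p$ is the only point of $Q_p$ with $z=0$,
we can choose $r_0<R$ so that the conditions
\begin{equation}\label{r0}
y\perp y_0,\quad z(x)=z(y),\quad |\kappa y|=R,\quad
|\kappa y_0|\le r_0,\quad|\kappa x|\le r_0
\end{equation}
are incompatible. We require the same for~$M'$.

The analytic set $T^1(a)\ni a$ has pure positive dimension. So it contains a
path $b(s)$, $0\le s\le1$, with $b(0)=a$, $\|b(s)\|\le R$ and $\|b(1)\|=R$. By
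symmetry we may assume that $|\pi b(1)|=R$. Lift $\pi b(s)$ to a path
$y(s)=(z(s),w(s))$ in $U$, and put
$$
x(s,t)=\bigl(z(s),\theta(z(s),\conj{y(t)})\bigr)\in Q_{y(t)},
\qquad 0\le t\le s\le1.
$$
Then $x(s,0)=y(s)$, while $x(s,s)$ is the Schwarz reflection of $y(s)$ in the
curve $M\cap\{z=z(s)\}$. So these two points either coincide and lie on~$M$, or
lie on opposite sides of~$M$.

Suppose that the required chain does not exist. Let $K=\{(s,t):x(s,t)\in M\}$.
Let $K_0\subset K$ consist of those $(s,t)$ for which there is a germ $c\in N$
over $\kappa x(s,t)$ with $c\perp b(t)$ and $\|c\|<r$. This set is open in~$K$.
It is closed by Lemma~\ref{refl}, because the value $\|c\|=r$ is excluded. It
contains $(0,0)$, and it misses the side $s=1$ by~\eqref{r0}.

We claim that $(s,0)\in K_0$ if and only if $(s,s)\in K_0$. In both cases the
germ $c$ lies over $\pi b(s)$. In the first case $c\perp a$ and $b(s)\perp a$. In
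the second, $c\perp c$ and $b(s)\perp c$. Either way, $c=b(s)$ by
Lemma~\ref{uniq}(ii). Hence $c\perp b(0)$ and $c\perp b(s)$, which proves the
claim.

Glue $(s,0)$ to $(s,s)$, turning the triangle into a disc centred at $(0,0)$. The
image of $K_0$ is open and closed in the compact image of~$K$, contains the
centre, and misses the boundary circle. So there is a loop which avoids the
image of $K$ and winds once round the centre. Along this loop, the side of $M$
containing $x(s,t)$ changes exactly when the seam is crossed. This is impossible
for a loop with odd winding number.
\end{proof}

\subsection{Compactness or collapse}

\begin{prop}\label{equi}
Let $a_\nu$ be regular germs, $k\le3$, and let $\tau_\nu\in T^k(a_\nu)$ converge
to~$\tau$ with $\|\tau\|<1$. Suppose that the germs $c_\nu=\ell(\tau_\nu)$ are
real and that $x=e(\tau)$ is not exceptional. Then almost all $c_\nu$ extend to
sections of $\GG$ over a fixed neighbourhood of~$x$. Every germ of these sections
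ends a chain in $T^{k+1}(a_\nu)$ whose norm is bounded by a constant less
than~$1$.
\end{prop}

\begin{proof}
We begin with an auxiliary statement.

\smallskip
$(*)$ {\it Let $l\le4$, and let $\sigma_\nu\in T^l(a_\nu)$ converge to $\sigma$,
with $\|\sigma\|<1$ and $e(\sigma)=x$. For every neighbourhood $O\ni\sigma$ there
is a neighbourhood $V\ni x$ such that, for almost all~$\nu$, every path $y(t)$
in $V$ with $y(0)\perp e(\sigma_\nu)$ is accompanied by a path $\sigma_\nu(t)$ in
$T^l(a_\nu)\cap O$ with $\sigma_\nu(0)=\sigma_\nu$ and
$e(\sigma_\nu(t))\perp y(t)$.}
\smallskip

Since $x$ is not exceptional, the function $\rho(e(\,\cdot\,),x)$ does not vanish
identically on any component of $T^l$ through~$\sigma$. So there is an affine
subspace $L\ni\sigma$ of codimension $l(n-1)-1$ such that $\sigma$ is an isolated
zero of this function on $L\cap T^l$. Take a small ball $O_1\Subset O$ about
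$\sigma$ with no such zeros on its boundary. Let $L_\nu$ be the translate of $L$
through $\sigma_\nu$, and put $C_\nu=L_\nu\cap T^l(a_\nu)\cap O_1$. This analytic
set has no isolated points. For $y$ in a small neighbourhood $V\ni x$ and almost
all~$\nu$, the function $\rho(e(\,\cdot\,),y)$ has no zeros on the boundary
of~$C_\nu$. Its zeros on $C_\nu$ are thus finite in number, and they persist
under small changes of $y$ by the argument principle. So the projection
$$
\{(\gamma,y)\in C_\nu\times V: e(\gamma)\perp y\}\to V
$$
is proper and open, with finite fibres. Such maps lift paths, and $(*)$ follows.

Let $x'=\lim\pi'c_\nu$, and fix $\eps>0$ with $|x'|+\eps<1$. Apply $(*)$ to
$\tau_\nu$, with neighbourhoods $O_m$ shrinking to $\tau$ and contractible
neighbourhoods $V_m$ shrinking to~$x$. Since $c_\nu\perp c_\nu$, a path in $V_m$
starting from $\pi c_\nu$ is accompanied by a path $\tau_\nu(t)$. By the lifting
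property, $c_\nu$ continues along it by germs
$c_\nu(t)\perp\ell(\tau_\nu(t))$ for as long as $|\pi'c_\nu(t)-x'|\le\eps$.
If, for some $m$ and almost all~$\nu$, the value $\eps$ is never reached, then the
monodromy theorem completes the proof.

Otherwise we can let $m$ tend slowly to infinity with $\nu$ and obtain paths
$\tau_\nu(t)$ and $c_\nu(t)$, $0\le t\le1$, such that, uniformly in~$t$,
$$
\tau_\nu(t)\to\tau,\qquad \pi c_\nu(t)\to x,\qquad
|\pi'c_\nu(t)-x'|\le\eps=|\pi'c_\nu(1)-x'|.
$$
The limit $S$ of the sets $\pi'c_\nu([0,1])$ is a continuum in $\wh U'$ with more
than one point. We shall show that $u\perp v$ for all $u,v\in S$, contradicting
Lemma~\ref{orth}.

Let $u=\lim\pi'c_\nu(t_\nu)$ and $v=\lim\pi'c_\nu(t_\nu')$. The chains
$\sigma_\nu=(\tau_\nu(t_\nu),c_\nu(t_\nu))\in T^{k+1}(a_\nu)$ converge to the
point $\sigma=(\tau,(x,u))$. Let $g_\nu(t)$ be the path in $\GG$ which goes back
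from $\ell(\tau_\nu(t_\nu))$ to $\ell(\tau_\nu(0))=c_\nu(0)$ and then forward to
$c_\nu(t_\nu')$. Its projection to $\wh U$ tends uniformly to~$x$, and
$g_\nu(0)\perp\ell(\sigma_\nu)$. Given $O\ni\sigma$, apply $(*)$ to $\sigma_\nu$
and $\pi g_\nu(t)$. By Lemma~\ref{uniq}(i), $\ell(\sigma_\nu(t))\perp g_\nu(t)$
for all~$t$. In particular,
$$
\pi'\ell(\sigma_\nu(1))\perp\pi'c_\nu(t_\nu'),\qquad \sigma_\nu(1)\in O.
$$
Passing to the limit in $\nu$ and then shrinking~$O$, we get $u\perp v$.
\end{proof}

A {\it collapse of $M$ into $M'$\/} at a point $q\in M$ is a sequence of maps
$F_\nu=g_\nu\circ\kappa$ converging uniformly near $q$ to a constant in~$\wh M'$,
where the $g_\nu$ are sections of $\GG$ over a fixed neighbourhood of $\kappa q$
which are real over~$\wh M$. Recentring~$\wh U'$, we may take the constant to
be~$0$. The model example is given by the dilations of the Heisenberg sphere.

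\begin{prop}\label{dich}
Let $a_\nu$ be real germs with $\|a_\nu\|\to0$. If this sequence is not tame,
then there is a collapse of $M$ into $M'$ or of $M'$ into~$M$. It is obtained from
$a_\nu$, respectively $a_\nu^{-1}$, by continuation through real germs.
\end{prop}

\begin{proof}
Moving the base points slightly, we may assume that the $a_\nu$ are regular.
Choose $r\in(0,r_0)$ different from the norms of all exceptional points of
$\wh M$ and~$\wh M'$. Let $(b_\nu,c_\nu)$ be the chains given by
Lemma~\ref{reach}. One of the two limit base points of $c_\nu$ has norm $r$ and
so is not exceptional. By symmetry, let it be $x=\lim\pi c_\nu$.
Proposition~\ref{equi} extends $c_\nu$ to sections $g_\nu$ over a neighbourhood
of~$x$. If $g=\lim g_\nu$ is constant, we have a collapse.

Otherwise $g$ is not constant on $\wh M$ near~$x$, so there is a nearby point
$x_1\in\wh M$ for which $g(x_1)$ is not exceptional. The germs of $g_\nu$ at $x_1$
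are real and end chains in $T^3(a_\nu)$. Proposition~\ref{equi} applies to their
inverses, so these germs form a tame sequence. Going back along the chains by
Lemma~\ref{refl}, we find that $a_\nu$ is tame.
\end{proof}

\begin{cor}\label{unif}
Suppose that $M$ and $M'$ are compact and neither collapses into the other. Then
all real germs between their Segre quotients extend biholomorphically to
neighbourhoods of a fixed size. In particular, they continue as real germs along
every path in~$M$.
\end{cor}

\begin{proof}
By Proposition~\ref{dich}, the extension is uniform for germs based near any
given point of $M\times M'$. This product is compact.
\end{proof}

\subsection{Continuation of a collapse}
We say that a collapse {\it continues\/} along a path if almost all $F_\nu$
continue along it, as compositions of $\kappa$ with sections of~$\GG$, through one
and the same finite chain of neighbourhoods. The continued maps still tend
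to~$0$, by Montel's theorem and uniqueness.

\begin{lem}\label{spread}
Every $p\in M$ is the centre of arbitrarily small balls $B$ such that the
following holds for every collapse at a point of $M\cap B$.
\begin{itemize}
\item[(i)] There are regular germs $a_\nu$ and a proper analytic subset
$H\subset B$ such that the collapse continues along every path in $B\setminus H$,
by germs ending chains in~$T^3(a_\nu)$.
\item[(ii)] There is a finite set $P$ such that the collapse continues along every
path in $(M\cap B)\setminus P$.
\end{itemize}
The paths are understood to start in the original domain of the collapse.
\end{lem}

\begin{proof}
For $q$ near~$p$, let $S_q$ be the connected manifold of triples with
$q\perp y_1\perp y_2\perp y_3$ whose $z$-coordinates lie in a fixed
polydisc~$\Delta$. We take $\Delta$ so small that $|\kappa y_i|<\frac12$. Choose
$b_0\in Q_p$ over $\Delta$ with $Q_{b_0}\ne Q_p$. Then choose a short vector $v_0$
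such that the disc $(\zeta v_0,\theta(\zeta v_0,\bar b_0))$, $|\zeta|\le1$, meets
$Q_p$ only at~$p$. Take $B$ so small that, for $q\in M\cap B$, for $b\in Q_q$
near $b_0$ and for $v$ near~$v_0$, the boundary of the disc
$$
\gamma(\zeta)=\bigl(z(q)+\zeta v,\ \theta(z(q)+\zeta v,\bar b)\bigr),
\qquad\gamma(0)=q,
$$
misses $Q_y$ for all $y\in B$. Then
$$
\Sigma=\{(b,\gamma(\zeta),y): |\zeta|<1,\ y\in B,\ \gamma(\zeta)\perp y\}\subset S_q
$$
is a finite branched covering of~$B$.

Let $g_\nu\circ\kappa$ be a collapse at $q\in M\cap B$. By Baire's theorem, we can
move $q$ slightly so that the germs $a_\nu$ of $g_\nu$ at $\kappa q$ are all
regular. The limit $T^3$ contains $\kappa(S_q)\times\{0\}$ near the constant
triple, hence everywhere. Let $E\subset S_q$ be the proper analytic subset over
which $\kappa(S_q)\times\{0\}$ meets a component of $T^3$ not contained in
$\wh U^3\times\{0\}$. Near a triple outside~$E$, the part of $T^3(a_\nu)$ close to
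$\wh U^3\times\{0\}$ is non-empty for almost all~$\nu$. It projects properly,
injectively and locally biholomorphically to a fixed connected open set of chains
of points, so it is a graph. By Lemma~\ref{uniq}(ii) these graphs agree on
overlaps.

The set $\Sigma$ is open in a connected manifold with coordinates $\zeta$
and~$z(y)$. As $b$ and $v$ vary, these manifolds sweep out an open subset
of~$S_q$. So we may choose $b$ and $v$ such that $\Sigma\cap E$ is nowhere dense
in~$\Sigma$. Let $H$ be the union of the projection of $\Sigma\cap E$, the branch
locus of $\Sigma\to B$, and the set where $\kappa$ is not locally biholomorphic.

A path in $B\setminus H$ starting near $q$ lifts to $\Sigma\setminus E$, with
$\zeta$ initially near~$0$, and then to $T^3(a_\nu)$. At the initial point, the
second and third germs of the lifted chain are germs of $g_\nu$, by
Lemma~\ref{uniq}. So the third germs give the required continuation. This
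proves~(i).

Let $P$ be the pre-image in $B$ of the exceptional set of~$a_\nu$. Suppose that
the collapse continues along a path $y(t)$ in $(M\cap B)\setminus P$ for $t<1$.
By finite type, $M\cap H$ has codimension at least two in~$M$, so initial segments
of the path can be pushed off $H$ within~$M$. By (i) and a diagonal choice, there
are real germs $c_\nu$ of the continuation, taken arbitrarily close to points
$y(t_\nu)$ with $t_\nu\to1$, which satisfy $\pi'c_\nu\to0$ and end chains of norm
at most $\frac12$ in $T^3(a_\nu)$. Proposition~\ref{equi} extends them to a fixed
neighbourhood of $\kappa y(1)$. This proves~(ii).
\end{proof}

Since $\dim M\ge3$, the set $(M\cap B)\setminus P$ is simply connected, and the
continuation in~(ii) is single-valued. It also follows that a connected
hypersurface which collapses at one point does so at a dense set of points. Hence
{\it if two connected hypersurfaces are locally equivalent and one of them
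collapses into~$M''$, then so does the other}.

\subsection{Algebraicity and the proof of Theorem~\ref{mainB}}

\begin{lem}\label{arc}
Let $g_\nu$ be sections of $\GG$ over a fixed neighbourhood of a point of~$\wh M$,
real over~$\wh M$. Suppose that $F_\nu=g_\nu\circ\kappa$ converge to a map $F$
into $\wh U'$ and that $F_\nu\ne F$. Then on some ball $V$ centred on $M$ there
are maps $G_s:V\to\wh U'$, holomorphic in $(s,x)$ for small $s\in\C$, such that
$G_0=F$ and, for $s>0$, the map $G_s$ differs from~$F$, has generic rank~$n$ and
sends $M$ to~$\wh M'$.
\end{lem}

\begin{proof}
Choose $q\in M$ at which the germs $a_\nu$ of $g_\nu$ are all regular. Carry out
the construction of $\Sigma$ inside the domain of~$F_\nu$. It shows that, over a
fixed ball about~$q$, every germ of $g_\nu$ ends a chain in~$T^3(a_\nu)$. So the
graph of $g_\nu$ lies in the projection of $T^3(a_\nu)$ to the last factor. These
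projections belong to a subanalytic family and have real dimension~$2n$, being
countable unions of graphs. As at the end of the proof of Lemma~\ref{family}, the
restrictions of $F_\nu$ to a fixed ball belong to a subanalytic family of maps.

Being holomorphic, having generic rank $n$ and sending $M$ to $\wh M'$ are
subanalytic conditions. By definable choice, there is a subanalytic curve of such
maps whose uniform distance from $F$ equals~$t$, for small $t>0$. The Puiseux
theorem with parameters~\cite{Pa} says that after a substitution $t=s^m$ this
curve is real analytic in $(s,x)\in\R\times M$ near $(0,q_1)$, for generic
$q_1\in M$. It is CR in~$x$, so it extends holomorphically in $(s,x)$.
\end{proof}

\begin{prop}\label{alg}
If $M$ admits a collapse, then some open piece of $M$ is equivalent to a piece of
a real algebraic hypersurface.
\end{prop}

\begin{proof}
Lemma~\ref{arc} gives a family $G_s$ with $G_0=0$. Let $\mathcal O$ be the local
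ring of $\C\times\wh U'$ at the origin, with maximal ideal~$\mathfrak m$. For
$h\in\mathcal O$, expand $h(s,G_s(x))$ in powers of~$s$. The leading coefficients
of these expansions form, together with~$0$, an algebra $\Lambda$ of holomorphic
functions on~$V$.

The transcendence degree of $\Lambda$ is at most~$n$, by the usual proof of
Abhyankar's inequality. Indeed, let $h_0,\dots,h_n$ have algebraically independent
leading coefficients. Multiplying by powers of~$s$, we may assume that their
expansions have the same order $m\ge1$. Every non-trivial linear combination of
the monomials $s^jh^\alpha$ with $j+m|\alpha|\le md$ then has order at most~$md$.
So these monomials are independent in $\mathcal O/\mathfrak m^{md+1}$. But their
number grows like $d^{n+2}$, while this space has dimension $O(d^{n+1})$.

For real $s>0$, the function $\rho'(G_s(x),G_s(y))$ vanishes for $x\perp y$ but
not identically. The same is true of its leading coefficient $R(x,y)$, which does
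not change if $\rho'$ is replaced by a Taylor polynomial of high degree. Consider
the span, over $\C\{s\}[s^{-1}]$, of the finitely many monomials in $G_s$ that
then occur. Its elements holomorphic at $s=0$ form a free $\C\{s\}$-module of
finite rank, since evaluation at suitable points of $V$ embeds this module in
some $\C\{s\}^m$. The values at $s=0$ of a basis are linearly independent
functions $l_i\in\Lambda$. Expanding in this basis gives
$$
R(x,y)=\sum c_{ij}\,l_i(x)\,\conj{l_j(y)}.
$$
The map $(l_i)$ has generic rank~$n$. Otherwise $R(x,\,\cdot\,)$, and hence~$Q_x$,
would be constant along curves. So $n$ of the functions $l_i$ are coordinates near
a generic point of~$M$, and the others are algebraic functions of them. In these
coordinates $M$ lies in the zero set of the non-zero algebraic function $R(x,x)$.
\end{proof}

Theorem~\ref{mainB} follows. By Proposition~\ref{alg}, the hypersurface $M$ admits
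no collapse. Neither does the locally equivalent hypersurface~$M'$. So
Corollary~\ref{unif} applies.\qed

\section{Global extension of local equivalences}

\subsection{General set-up}\label{setup}
Let $D$ and $D'$ be relatively compact pseudoconvex domains with real analytic
boundaries $M$ and $M'$ in Stein submanifolds of a Euclidean space. They are
Stein, and their boundaries are connected. Let $X$ be a neighbourhood of
$\conj D$ which retracts onto it by a deformation. Denote by $\wt X$ its universal
covering and by $\wt D$, $\wt M$ the pre-images of $D$,~$M$. The same notation is
used for~$D'$. We need two known extension results.
\begin{itemize}
\item[(H1)] The envelope of holomorphy of the universal covering of an inner
collar of $M$ is~$\wt D$, and $\wt M$ is connected (\cite{Ke};
see~\cite[\S2.3]{NS}).
\item[(H2)] For every neighbourhood $\omega\subset M$ of a point $p$ there is a
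neighbourhood $V\subset X$ of $p$ such that, for every finite set~$P$, functions
holomorphic in an arbitrarily thin inner neighbourhood of $\omega\setminus P$
extend to $V\cap D$.
\end{itemize}
In (H2), the set $P$ is removed by~\cite[Theorem~1.1]{MP}, which covers closed
sets of zero $(2n-3)$-dimensional measure. Then Tr\'epreau's one-sided extension
theorem (\cite{Tr}; see also~\cite{BER}) is applied to inward translates
of~$\omega$. The extension goes to the inner side because $D$ is Stein. By the
embedding theorem, both results hold for maps into Stein spaces of finite
embedding dimension.

Real germs respect the sides. Indeed, near its base point $g\circ\kappa$ maps the
inner side of $M$ into one component of $\wh U'\setminus\wh M'$. At a nearby
regular point both hypersurfaces are strictly pseudoconvex, so this component lies
in $\kappa'(D'\cap U')$.

Let $f$ be a local equivalence from $M$ to $M'$, lifted to the universal
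coverings. Consider all irreducible $n$-dimensional analytic germs in
$\wt D\times\wt D'$ obtained by analytic continuation from the graph of~$f$. They
are the points of a connected normal complex space~$\cA$, which is second
countable by the Poincar\'e--Volterra theorem. Its projections to $\wt D$ and
$\wt D'$ have generic rank~$n$. Let $A$ be its image in $\wt D\times\wt D'$, which
is not yet known to be closed.

\begin{prop}\label{cover}
Suppose that $M'$ is primitive, or that one of $M$, $M'$ collapses into one of
$M$,~$M'$. Then $\cA\to\wt D$ and $\cA\to\wt D'$ are branched coverings. If $M'$
is primitive, the first of them is biholomorphic.
\end{prop}

The proof occupies the next two subsections.

\subsection{Developing maps}\label{dev}
We shall construct a complex space~$Y$, an open set $\Omega\subset Y$, closed
discrete sets $P\subset\wt M$ and $P'\subset\wt M'$, and maps $F_\nu$, $F_\nu'$ of
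generic rank $n$ into~$Y$ with the following properties.
\begin{itemize}
\item[(a)] Every compact subset of $\wt D\cup(\wt M\setminus P)$ has a
neighbourhood on which almost all $F_\nu$ are holomorphic, send $\wt D$
into~$\Omega$, and send $\wt M$ into $Y\setminus\Omega$. The same holds
for~$F_\nu'$.
\item[(b)] $F_\nu=F_\nu'\circ f$ on a fixed open set. Hence $F_\nu(x)=F_\nu'(x')$
on any compact subset of $\cA$ for almost all~$\nu$.
\item[(c)] If $M'$ is primitive, then $F_\nu'$ is an immersion outside a set of
codimension two.
\item[(d)] Every point of $M\times M'$ has a neighbourhood in all of whose lifts
to $\wt X\times\wt X'$ the volume of $A$ is bounded by the same constant.
\end{itemize}

\subsubsection*{The case without collapse}
Here $M'$ is primitive. By Corollary~\ref{unif}, $f$ continues along $M$ as a
holomorphic map, and all its branches are defined and uniformly bounded on balls
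of a fixed radius. By (H2) and (H1), it extends to a map $F:\wt D\to D'$
holomorphic across~$\wt M$. Put $Y=X'$, $\Omega=D'$ and $F_\nu=F$, let $F_\nu'$ be
the covering projection, and let $P$ and $P'$ be empty. The set $A$ is the graph
of a lift of~$F$, so (d) follows from the Cauchy estimates.

\subsubsection*{The case with collapse}
By Lemma~\ref{spread}, there is a collapse $F_\nu$ of $M$ at a point in the domain
of~$f$. Its target is a Segre quotient $Y=\wh U''$ of the boundary of
$D''\in\{D,D'\}$. Then $F_\nu'=F_\nu\circ f^{-1}$ is a collapse of~$M'$. Put
$\Omega=\kappa''(D''\cap U'')$. This open set misses~$\wh M''$, and it is Stein as
the image of a Stein manifold under a finite surjection.

Let $W$ be the space of germs, at points of~$D$, of sequences of holomorphic maps
from a common neighbourhood into~$\Omega$. Two sequences are identified if they
agree for almost all~$\nu$. The components of $W$ are unramified Riemann domains
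over~$D$. Maps into $\Omega$ extend from a Hartogs figure to its polydisc, so the
same is true of sections of~$W$. By the Docquier--Grauert theorem~\cite{DG}, the
components of $W$ are Stein.

Cover $M$ by finitely many balls $B$ from Lemma~\ref{spread}. Each branch of the
collapse in $B$ defines a section of $W$ over an inner neighbourhood of $M\cap B$
minus a finite set. By (H2), this section extends to an inner neighbourhood of
$M\cap B$ which does not depend on the branch. So our germ of a section continues
along all paths in a fixed collar, and by (H1) it extends to a map $\wt D\to W$.
The same is done for~$D'$. This gives (a) and~(b).

If $M'$ is primitive, the branches of $F_\nu'$ along $M'$ are immersions. We then
admit into the definition of $W$ over $D'$ only maps which are immersions outside
codimension two. This property survives extension from a Hartogs figure, since
every complex hypersurface in the polydisc meets the figure. This gives~(c).

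To prove (d), take any lifts of balls $B$ and $B'$ from Lemma~\ref{spread}. Let
$a_\nu,H$ and $a_\nu',H'$ be given by part~(i) of that lemma for the corresponding
branches. By (b), a compact part of $\cA$ lying over
$(B\setminus H)\times(B'\setminus H')$ is mapped, for almost all~$\nu$, into the
set
$$
\{(x,x'): \pi g=\kappa x,\ \pi g'=\kappa'x',\ \pi'g=\pi'g'
\text{ for some }g\in\ell(T^3(a_\nu)),\ g'\in\ell(T^3(a_\nu'))\}.
$$
This set is a countable union of finite correspondences, so it has real dimension
at most~$2n$. By Lemma~\ref{family}, it belongs to a subanalytic family which does
not depend on the lifts. Its volume is therefore bounded by a constant. The parts
of $\cA$ over $H$ and $H'$ have measure zero, and (d) follows.

\subsection{Proof of Proposition~\ref{cover} and Theorem~\ref{mainA}}
Let $G$ be a relatively compact open subset of the complement of
$$
(\wt M\times\wt M')\cup(P\times\wt X')\cup(\wt X\times P')
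$$
in $\wt X\times\wt X'$. By (a), for almost all $\nu$ the equation
$F_\nu(x)=F_\nu'(x')$ on $G\cap(\wt D\times\wt D')$ defines an analytic set which
is {\it closed in\/}~$G$. Each germ from $\cA$ at a point of $G$ lies in almost
all of these sets. They have dimension $n$ at generic points of the germ, where
$F_\nu'$ is an immersion. Hence $A\cap G$ is a countable union of closed
irreducible $n$-dimensional analytic subsets of~$G$.

The next lemma is an estimate of Chern--Levine--Nirenberg type.

\begin{lem}\label{vol}
Property {\rm(d)} holds at every point of $\conj D\times\conj{D'}$.
\end{lem}

\begin{proof}
The set $K$ where it fails is compact and misses $M\times M'$. Suppose that $K$ is
not empty, and let $\xi_0\in K$ be farthest from the origin of the ambient
Euclidean space. Take a small ball about~$\xi_0$, of diameter less than~$1$, whose
closure misses $M\times M'$. Let $\chi\ge0$ be a cut-off function supported in it
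and equal to $1$ near~$\xi_0$. For small $\eta>0$, the function
$$
v(\xi)=\mathrm{Re}\,\langle\xi-\xi_0,\xi_0\rangle+\eta+\eta|\xi-\xi_0|^2
$$
is positive at $\xi_0$ and negative on $K\cap\operatorname{supp}d\chi$. So the
volume of $A$ over $\{v\ge0\}\cap\operatorname{supp}d\chi$ is bounded uniformly in
all lifts of the ball.

Fix a lift. Let $p_i$ and $p_j'$ be the finitely many points of $P$ and $P'$ in
the projections of its closure. Put
$$
u_\eps=\max\Bigl(0,\ v+\eps\sum\log|x-p_i|+\eps\sum\log|x'-p_j'|\Bigr).
$$
This function is continuous and plurisubharmonic, and
$\operatorname{supp}\chi\cap\operatorname{supp}u_\eps$ lies in a set $G$ as above.
Let $\beta=dd^c|\xi|^2$. Integrating by parts on each component of $A\cap G$ and
summing, we obtain
$$
\eta\int_{A\cap\{\chi=1,\ u_\eps>0\}}\beta^n
\le\int_A u_\eps\,|dd^c\chi\wedge\beta^{n-1}|\le C.
$$
The constant depends neither on the lift nor on~$\eps$. Letting $\eps\to0$, we
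find that $\xi_0\notin K$, a contradiction.
\end{proof}

By Lemma~\ref{vol} and Lelong's lower bound for volumes, the countable unions
above are locally finite. Bishop's extension theorem now shows that the closure
$\conj A$ of $A$ in $\wt D\times\wt X'$ is analytic. Let $\mathcal F$ consist of
the translates of $\conj A$ by the deck transformations of~$\wt X'$, together with
their limits. By Lemma~\ref{vol} and Bishop's compactness theorem, $\mathcal F$ is
a compact family of purely $n$-dimensional analytic subsets of
$\wt D\times\wt X'$. They all lie in $\wt D\times(\wt D'\cup\wt M')$.

A holomorphic disc in the closure of a smooth pseudoconvex domain which meets the
boundary lies in the boundary. In our case it must be constant. Therefore, near
any of its points $(x,x')$ with $x'\in\wt M'$, a member of $\mathcal F$ coincides
with $\wt D\times\{x'\}$. In particular $\conj A=A$, because $A$ has generic rank
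$n$ over~$\wt D'$. Thus $A$ is a closed analytic set and $\cA$ is its
normalization.

Fix $x_0\in\wt D$. Let $L$ be the set of all $x'$ such that $(x_0,x')$ is a
non-isolated point of the fibre over $x_0$ of some member of~$\mathcal F$. This
set is closed in~$\wt X'$, invariant under deck transformations, and contained
in~$\wt D'$. So its image in $D'$ is a compact set with a germ of a complex curve
through each of its points. By the maximum principle for $|x'|^2$, the set $L$ is
empty.

It follows that, as a neighbourhood $O$ shrinks to~$x_0$, the diameters of the
connected components of $A\cap(O\times\wt X')$ tend to zero uniformly, in a metric
lifted from $X\times X'$. Otherwise, translating these components and passing to
the limit would produce a non-trivial continuum in the fibre of a member
of~$\mathcal F$. So for small $O$ each component is proper over~$O$, with finite
fibres. Hence $\cA\to\wt D$ is a branched covering. The same argument applies to
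$\cA\to\wt D'$.

Let $M'$ be primitive. Near a point of $\cA$ where $F_\nu'$ is an immersion, the
identity $F_\nu(x)=F_\nu'(x')$ determines $x'$ from~$x$, so $\cA\to\wt D$ is
unramified there. By~(c), this leaves out a set of codimension at least two. By the
purity of the branch locus, $\cA\to\wt D$ is unramified everywhere. Since $\wt D$
is simply connected, this map is biholomorphic. Proposition~\ref{cover} is proved.

The composition $\wt D\cong\cA\to\wt D'$ is the branched covering required in
Theorem~\ref{mainA}. If $M$ is primitive as well, we apply the proposition to
$f^{-1}$ and see that this map is biholomorphic. Theorem~\ref{A2} is the case in
which $D'$ is the ball. Under the assumptions of Theorem~\ref{A1} there is no
collapse, by Proposition~\ref{alg}. So the map is holomorphic across $\wt M$ by the
first case of~\S\ref{dev}. If both boundaries are primitive, the same applies to
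its inverse.\qed

\subsection{Proof of Theorem~\ref{mainC}}
Let $h:D\to D'$ be the proper map and $M$ a component of~$\partial D$. Let $S$ be
the set of points $q\in M$ near which
\begin{equation}\label{hg}
\kappa'\circ h=g\circ\kappa\quad\text{on }D
\end{equation}
for some real germ $g$ at $\kappa q$ with values in a Segre quotient
of~$\partial D'$. This set is open. At its points the cluster set of $h$ is finite
and connected, so $h$ extends continuously to~$S$. By~\cite{DP3}, a continuous CR
map between real analytic hypersurfaces of finite type in $\C^n$ extends
holomorphically. Hence $h$ extends across~$S$.

Let us show that $S$ is closed. Suppose that $q_\nu\in S$ tend to~$p$. Centre the
Segre quotients at $p$ and $\lim h(q_\nu)$, and apply Proposition~\ref{dich} to the
corresponding germs~$a_\nu$. If they are tame, then their extensions
satisfy~\eqref{hg} on a fixed one-sided neighbourhood of~$p$. So does their
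biholomorphic limit, and $p\in S$.

It remains to exclude a collapse. The set
$$
\Gamma=\{(\kappa x,\kappa'h(x)): x\in D\cap U,\ h(x)\in U'\}
$$
has finite fibres over both factors. Since $h$ is proper, it is a closed analytic
subset both of $(\wh U\setminus\wh M)\times\wh U'$ and of
$\wh U\times(\wh U'\setminus\wh M')$. Identity~\eqref{hg} persists when $g$ is
continued along a path in~$M$. So, whichever the direction of the collapse, the
graphs of almost all collapsing maps over a fixed one-sided open set lie
in~$\Gamma$. Their values at a fixed point of this open set belong to a finite set
disjoint from the target hypersurface. They cannot converge to a point of that
hypersurface. Thus $S$ is closed.

If $D$ fails to be pseudoconvex at some point of~$M$, then $h$ extends across an
open piece of $M$ and is a local equivalence at its generic points. Then $S$ is not
empty, so $S=M$. This covers every component of $\partial D$ except possibly the
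outer one.

Suppose finally that the outer component $M$ bounds a pseudoconvex domain
$D_1\supset D$. By the Hartogs theorem, $h$ extends to~$D_1$. Its cluster set at
$M$ lies in one component $M'$ of~$\partial D'$. The fibres of the extension are
compact, hence finite, so it is an open map. Its image is a bounded open set with
boundary in~$M'$, and is therefore the bounded domain $D_1'$ enclosed by~$M'$. Thus
$h:D_1\to D_1'$ is proper and $D_1'$ is pseudoconvex. In this case $h$ extends
across $M$ by~\cite{BR,DF2}.\qed

\subsection{Boundaries without symmetries}
By an infinitesimal automorphism of a hypersurface we mean a germ, at any of its
points, of a holomorphic vector field whose real part is tangent to it. The last
result requires neither pseudoconvexity nor primitivity.

\begin{prop}\label{rigid}
Let $D$ and $D'$ be relatively compact domains in Stein manifolds of dimension
$n\ge2$. Suppose that their boundaries $M$ and $M'$ are connected, real analytic,
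and have no non-zero infinitesimal automorphisms. Then every local equivalence from
$M$ to $M'$ extends to a proper holomorphic correspondence between $D$ and~$D'$.
\end{prop}

\begin{proof}
A family $G_s$ as in Lemma~\ref{arc} would give the non-zero infinitesimal
automorphism $(d_xG_s)^{-1}\partial_sG_s$ at a generic point. So there is no
collapse, and every tame sequence of real germs converges in~$\GG$. By
Proposition~\ref{dich}, every sequence of real germs with convergent base points
converges. Hence the correspondences $\{g(\kappa x)=\kappa'x'\}$, taken over all
real germs~$g$, form an analytic set near $M\times M'$. Near this product the set
has finite fibres over both factors, and on it $x\in M$ if and only if $x'\in M'$.

This set defines a holomorphic map from a neighbourhood of $M$ to a symmetric power
of the Stein manifold containing~$D'$. By the Hartogs theorem, the map extends
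to~$D$. We obtain a finite branched covering $A\to D$ containing the graph of the
given equivalence over~$D$. The second projection of $A$ has finite fibres, because
a fibre of positive dimension would have to approach~$M$. So this projection is
open, and its image is a relatively compact open set with boundary in~$M'$. The
complement of $\conj{D'}$ is connected and not relatively compact. Therefore the
image is~$D'$, and $A\to D'$ is proper.
\end{proof}

\begin{thebibliography}{BER}

\bibitem[BER]{BER} M.~S.~Baouendi, P.~Ebenfelt, L.~P.~Rothschild, {\it Real
submanifolds in complex space and their mappings}, Princeton Univ. Press, 1999.

\bibitem[BR]{BR} M.~S.~Baouendi, L.~P.~Rothschild, {\it Germs of CR maps between
real analytic hypersurfaces}, Invent. Math. {\bf 93} (1988), 481--500.

\bibitem[BS]{BS} D.~Burns, S.~Shnider, {\it Spherical hypersurfaces in complex
manifolds}, Invent. Math. {\bf 33} (1976), 223--246.

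\bibitem[CJ]{CJ} S.-S.~Chern, S.~Ji, {\it On the Riemann mapping theorem}, Ann. of
Math. {\bf 144} (1996), 421--439.

\bibitem[Ch]{Ch} E.~M.~Chirka, {\it Complex analytic sets}, Kluwer, 1989.

\bibitem[DF1]{DF1} K.~Diederich, J.~E.~Forn\ae ss, {\it Pseudoconvex domains with
real-analytic boundary}, Ann. of Math. {\bf 107} (1978), 371--384.

\bibitem[DF2]{DF2} K.~Diederich, J.~E.~Forn\ae ss, {\it Proper holomorphic mappings
between real-analytic pseudoconvex domains in $\C^n$}, Math. Ann. {\bf 282} (1988),
681--700.

\bibitem[DP1]{DP1} K.~Diederich, S.~Pinchuk, {\it Proper holomorphic maps in
dimension $2$ extend}, Indiana Univ. Math. J. {\bf 44} (1995), 1089--1126.

\bibitem[DP2]{DP2} K.~Diederich, S.~Pinchuk, {\it Reflection principle in higher
dimensions}, Doc. Math., Extra Vol. ICM 1998, II, 703--712.

\bibitem[DP3]{DP3} K.~Diederich, S.~Pinchuk, {\it Regularity of continuous CR maps
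in arbitrary dimension}, Michigan Math. J. {\bf 51} (2003), 111--140.

\bibitem[DG]{DG} F.~Docquier, H.~Grauert, {\it Levisches Problem und Rungescher Satz
f\"ur Teilgebiete Steinscher Mannigfaltigkeiten}, Math. Ann. {\bf 140} (1960),
94--123.

\bibitem[DM]{DM} L.~van den Dries, C.~Miller, {\it Geometric categories and
o-minimal structures}, Duke Math. J. {\bf 84} (1996), 497--540.

\bibitem[HX]{HX} X.~Huang, M.~Xiao, {\it Bergman--Einstein metrics, hyperbolic
metrics and Stein spaces with spherical boundaries}, arXiv:1604.07065.

\bibitem[Ke]{Ke} H.~Kerner, {\it \"Uberlagerungen und Holomorphieh\"ullen}, Math.
Ann. {\bf 144} (1961), 126--134.

\bibitem[MP]{MP} J.~Merker, E.~Porten, {\it On wedge extendability of CR-meromorphic
functions}, Math. Z. {\bf 241} (2002), 485--512; arXiv:math/0006178.

\bibitem[NS]{NS} S.~Nemirovski, R.~Shafikov, {\it Uniformization of strictly
pseudoconvex domains.~I}, Izv. Math. {\bf 69} (2005); arXiv:math/0407316.

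\bibitem[Pa]{Pa} W.~Paw\l ucki, {\it Le th\'eor\`eme de Puiseux pour une application
sous-analytique}, Bull. Polish Acad. Sci. Math. {\bf 32} (1984), 555--560.

\bibitem[Pi1]{Pi1} S.~Pinchuk, {\it On the analytic continuation of holomorphic
mappings}, Math. USSR-Sb. {\bf 27} (1975), 375--392.

\bibitem[Pi2]{Pi2} S.~Pinchuk, {\it On holomorphic mappings of real analytic
hypersurfaces}, Math. USSR-Sb. {\bf 34} (1978), 503--519.

\bibitem[PSS]{PSS} S.~Pinchuk, R.~Shafikov, A.~Sukhov, {\it Some aspects of
holomorphic mappings: a survey}, arXiv:1703.07243.

\bibitem[Sh]{Sh} R.~Shafikov, {\it Analytic continuation of holomorphic
correspondences and equivalence of domains in $\C^n$}, Invent. Math. {\bf 152}
(2003), 665--682; arXiv:math/0201247.

\bibitem[Tr]{Tr} J.-M.~Tr\'epreau, {\it Sur le prolongement holomorphe des fonctions
C-R d\'efinies sur une hypersurface r\'eelle de classe $C^2$ dans $\C^n$}, Invent.
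Math. {\bf 83} (1986), 583--592.

\bibitem[Vi]{Vi} A.~G.~Vitushkin, {\it Real-analytic hypersurfaces in complex
manifolds}, Russian Math. Surveys {\bf 40}:2 (1985), 1--35.

\bibitem[We]{We} S.~Webster, {\it On the mapping problem for algebraic real
hypersurfaces}, Invent. Math. {\bf 43} (1977), 53--68.

\end{thebibliography}

\end{document}
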